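\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\epsilon}
\newcommand{\hk}{\mathsf p}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Sharp stability of tori]{Sharp Gromov--Hausdorff estimates for harmonic maps into flat tori}
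\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a sharp two-sided form of the characterization of almost flat tori by harmonic maps due to Honda, Ketterer, Mondello, Perales and Rigoni. Under a lower Ricci bound alone, an $n$-manifold that is $\e$-close to a flat $n$-torus admits a harmonic diffeomorphism $\Phi$ onto it with
$\fint|\nabla d\Phi|^p\le C\e^{2p/5}/(2-p+\e^{4/5})$ for $1\le p\le2$.
This order is attained for all $p$ and $\e$ simultaneously, and the case $p=2$ disproves a conjecture of those authors. Conversely, for every $1<p\le 2$ we bound the distance to a flat torus by the optimal function of $\|\nabla d\Phi\|_{L^p}$, allowing collapse. Finally, on a torus $\|\nabla d\Phi\|_{L^2}^2$ is comparable to the absolute value of Perelman's $\lambda$. This gives the optimal rate of stability for tori with almost nonnegative scalar curvature in all dimensions $n\ge3$.
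\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Related known results}
By work of Colding and Cheeger--Colding \cite{Co,CC97}, a closed $n$-manifold with first Betti number $n$, bounded diameter and almost nonnegative Ricci curvature is Gromov--Hausdorff close to a flat torus. Carron, Mondello and Tewodrose \cite{CMT} extended this to Kato bounds by studying the Albanese map.

Honda, Ketterer, Mondello, Perales and Rigoni \cite[Theorem 1.4]{HKMPR} considered an arbitrary lower Ricci bound, together with a diameter bound. They call a harmonic map $M\to\R^n/\Z^n$ \emph{$(\delta;L,\tau)$-harmonic} if its averaged energy is at most $L$, its averaged Gram matrix has determinant at least $\tau$, and the Hessian of each component has mean square at most $\delta$. They proved that such a map, with $\delta$ small, forces $M$ to be close to a flat torus. They proved the converse under the additional hypothesis that the negative part of the smallest Ricci eigenvalue is small in $L^1$, and conjectured that this hypothesis is unnecessary \cite[Remark 1.5]{HKMPR}.

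Using Stern's inequality, they deduced the stability of non-collapsed $3$-tori for which the negative part $R^-$ of the scalar curvature is small in $L^1$. Bryden and Xie \cite{BX} extended this to all dimensions, under a lower bound on the stable systole, by means of harmonic spinors. The Gromov--Hausdorff conclusions in \cite{HKMPR,BX} come from compactness and carry no rate.

Bi-H\"older estimates for harmonic and related maps, with an unspecified exponent tending to $1$, are due to Cheeger, Jiang and Naber \cite{CJN} and Honda and Peng \cite{HP}. On balls of almost maximal volume with nonnegative Ricci curvature, Xu \cite{Xu} bounds the scalar curvature integral and the Hessian energy of suitable harmonic coordinates linearly by the volume deficit. Under two-sided sectional curvature bounds and an injectivity radius bound, Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite{FIKLN} showed that $\e$-close manifolds are $(1+C\e^{2/3})$-bi-Lipschitz.

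Here we determine the optimal estimates in both directions of \cite[Theorem 1.4]{HKMPR}.

\subsection{Results}
Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$. We scale the lower Ricci bound to $\ric_M\ge-1$, and $\|\cdot\|_p$ is the $L^p$ norm for the volume measure normalized to have mass one.

\begin{definition}
Let $\Phi:M\to\R^n/\Gamma$ be a harmonic map into a flat $n$-torus, and let $u=(u^1,\dots,u^n)$ be its lift to universal covers. Its \emph{Gram matrix} is $G=(\langle du^a,du^b\rangle)_{ab}$. We call $\Phi$ \emph{normalized} if $\fint_MG=I$.
\end{definition}

A $(\delta;L,\tau)$-harmonic map satisfies $\fint G\ge\tau(2L)^{1-n}I$. It therefore becomes normalized after a controlled linear change of the target. For $1<p\le2$ and small $\delta>0$ put
\[
\omega_{n,p}(\delta)=
\begin{cases}
\delta&\text{if }n=2,\\
\delta\sqrt{\log(1/\delta)}&\text{if }(n,p)=(3,2),\\
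\delta^{2p/(n-1+p)}&\text{otherwise.}
\end{cases}
\]

\begin{theorem}[Sharp characterization of almost flat tori]\label{main}
Let $D\ge1$, and suppose that $\ric_M\ge-1$ and $\diam_M\le D$.
\begin{enumerate}
\item For $1<p\le2$ there are $\delta_0,C>0$, depending only on $n,D,p$, with the following property. If $\Phi$ is a normalized harmonic map with $\|\nabla d\Phi\|_p\le\delta\le\delta_0$, then $\Phi$ is a covering map. Its lift $\Phi':M\to T'=\R^n/\Phi_*\pi_1(M)$ is a diffeomorphism, and for all $x,y\in M$
\begin{equation}\label{distortion}
|d_{T'}(\Phi'(x),\Phi'(y))-d_M(x,y)|\le C\,\omega_{n,p}(\delta).
\end{equation}
\item For $v>0$ there are $\e_0,C>0$, depending only on $n,D,v$, with the following property. If $d_{GH}(M,T)\le\e\le\e_0$ for a flat $n$-torus $T$ of volume at least $v$, then there is a harmonic diffeomorphism $\Phi:M\to T$ such that
\begin{equation}\label{hess}
\fint_M|\nabla d\Phi|^p\le C\,\frac{\e^{2p/5}}{2-p+\e^{4/5}}\qquad\text{for all }1\le p\le2 .
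\end{equation}
Moreover $\|G-I\|_1\le C\e^{4/5}$, and for all $x,y\in M$
\begin{equation}\label{holder}
C^{-1}d_M(x,y)^{1+C\e^{2/3}}\le d_T(\Phi(x),\Phi(y))\le(1+C\e^{2/3})\,d_M(x,y).
\end{equation}
\end{enumerate}
\end{theorem}

Part (1) involves no volume bound, and part (2) involves no integral curvature hypothesis. For $1<p<2$ the two parts are converse to each other.

\begin{theorem}[Optimality]\label{sharp}
In every dimension $n\ge2$ there are Riemannian tori $M$ with $\ric_M\ge-1$ and $\diam_M\le n$ showing the following.
\begin{enumerate}
\item For $1<p\le2$ and every small $\delta$, $M$ may carry a normalized harmonic map with $\|\nabla d\Phi\|_p\le\delta$ and be at Gromov--Hausdorff distance at least $c(n,p)\,\omega_{n,p}(\delta)$ from every flat torus.
\item For every small $\e$, $M$ may be $\e$-close to $\R^n/\Z^n$ while every harmonic map into a flat $n$-torus with $\fint G\ge aI$, $a>0$, satisfies
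\[
\fint_M|\nabla d\Phi|^p\ge c(n)\,a^{p/2}\frac{\e^{2p/5}}{2-p+\e^{4/5}}\qquad\text{for all }1\le p\le2.
\]
\item Neither occurrence of $\e^{2/3}$ in \eqref{holder} can be replaced by $o(\e^{2/3})$.
\end{enumerate}
\end{theorem}

For $p=2$ the lower bound in (2) does not depend on $\e$. Hence \emph{the conjecture in \cite[Remark 1.5]{HKMPR} is false in every dimension $n\ge2$}. The examples even have sectional curvature at least $-1$. The next theorem identifies the hypothesis that is necessary and sufficient when $p=2$. Let $\lambda(M)$ be Perelman's invariant, the lowest eigenvalue of $-4\Delta+R$.

\begin{theorem}[The endpoint $p=2$]\label{lambda}
Let $M$ be diffeomorphic to a torus, with $\ric_M\ge-1$ and $\diam_M\le D$. Then every normalized harmonic map satisfies
\[
C^{-1}|\lambda(M)|\le\fint_M|\nabla d\Phi|^2\le C|\lambda(M)|,\qquad C=C(n,D).
\]
Moreover $0\le-\lambda(M)\le C\fint_MR^-$.
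\end{theorem}

\begin{corollary}\label{scalar}
Let $M$ be as in Theorem \ref{lambda}, with $n\ge3$. If $\fint_MR^-\le\delta$, or if $\lambda(M)\ge-\delta$, where $\delta\le\delta_0(n,D)$, then the Albanese map is a diffeomorphism onto a flat torus $T$ with
\[
d_{GH}(M,T)\le C(n,D)\begin{cases}\sqrt{\delta\log(1/\delta)}&\text{if }n=3,\\ \delta^{2/(n+1)}&\text{if }n\ge4.\end{cases}
\]
These rates are optimal.
\end{corollary}

\subsection{Strategy of proofs and remarks}
Theorem \ref{main} rests on two estimates.

The first, Theorem \ref{linear}, is a version of the transformation theorem of Cheeger, Jiang and Naber \cite{CN,CJN} with linear dependence on the error at every scale. We push the heat kernel forward by the harmonic map and compare its entropy with that of a Gaussian. The monotonicity of the Nash entropy \cite{Ni} then bounds the rate at which $G$ can degenerate.

The second, Proposition \ref{weak}, converts distance information into information on $G$. Approximate solutions of the eikonal equation show that, in each direction $\xi$, the metric error is the $\xi$-derivative of a function of size $\e$. Averaging over $\xi$ gains half a derivative, as in the velocity averaging lemma of Golse, Lions, Perthame and Sentis \cite{GLPS}. The error at scale $r$ is thus $\e r^{-1/2}$, while the Ricci bound controls smaller scales at the cost $r^2$. The two balance at $r=\e^{2/5}$.

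The examples for Theorem \ref{sharp}(2) have many smoothed cone points. Gradients of harmonic functions vanish at such points, a fact exploited by De Philippis and N\'u\~nez-Zimbr\'on \cite{DN}. In Theorem \ref{lambda}, the idea of multiplying a harmonic spinor by a harmonic form appears in \cite{BX}.

We do not treat the endpoint $p=1$ of \eqref{distortion}. We also leave open whether \eqref{hess} can be strengthened to a weak-$L^2$ bound.

\section{Preliminaries}

Let $N$ be the universal cover of $M$. Functions on $M$ are identified with their lifts. Balls $B_s(x)$ and the distance $d$ are those of $N$, and $\A_sf(x)=\fint_{B_s(x)}f$. The letters $C,c$ denote positive constants that may change from line to line. We use freely the volume comparison, Laplacian comparison, Poincar\'e and mean value inequalities that follow from $\ric\ge-1$.

\subsection{Heat flow}
Let $P_t$ be the heat semigroup, which commutes with lifting, and let $\hk_t$ be its kernel on $N$. For $0<t\le100$ and $d=d(x,y)$, the Gaussian estimates \cite{LY,Da} give
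\begin{equation}\label{gauss}
\hk_t(x,y)\ge\frac{c\,e^{-d^2/3t}}{\vol B_{\sqrt t}(x)},\qquad
\hk_t+\sqrt t\,|\nabla \hk_t|+t|\partial_t\hk_t|\le\frac{Ce^{-d^2/5t}}{\vol B_{\sqrt t}(x)},
\end{equation}
with constants depending only on $n$. Hence, for $t\le50$, we have $\A_{\sqrt t}|f|\le CP_t|f|$ and
\begin{equation}\label{smooth}
\sqrt t\,|\nabla P_tf|+t|\Delta P_tf|\le CP_{2t}|f|,\qquad \sqrt t\,|\Delta P_tf|\le CP_{2t}|\nabla f|.
\end{equation}
The Li--Yau Harnack inequality \cite{LY} states that, for $f\ge0$ and $0<t<s$,
\begin{equation}\label{harnack}
P_tf(y)\le(s/t)^n\exp\Big(\frac{d(x,y)^2}{2(s-t)}+C(s-t)\Big)P_sf(x).
\end{equation}
Together with Fubini's theorem and volume doubling, it gives
\begin{equation}\label{fubini}
P_t(f\,\A_sh)\le CP_{2t}(h\,\A_sf)\qquad\text{for }f,h\ge0\text{ and }s\le\sqrt t\le1.
\end{equation}
If $\diam_M\le D$, the heat kernel of $M$ itself satisfies
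\begin{equation}\label{ultra}
\vol(M)\,\hk^M_t(x,y)\le C(n,D)\,t^{-n/2}e^{-d_M(x,y)^2/5t}\qquad(0<t\le2).
\end{equation}
In particular, if $f\ge0$ and $\Delta f\ge-af$ on $M$, then
\begin{equation}\label{sub}
f\le e^aP_1f\le C(n,D,a)\|f\|_1 .
\end{equation}

We also use the John--Nirenberg inequality in doubling spaces \cite[Chapter 3]{BB}, in the following form. If $s\le1$ and $f$ has mean oscillation at most $L$ on all balls of radius at most $s$ centered in $B_{2s}(x)$, then $\fint_{B_s(x)}\exp(c|f-\A_sf(x)|/L)\le C$.

\subsection{Splitting maps}
\begin{theorem}[\cite{CC96,CJN}]\label{split}
For every $\eta>0$ there is $\eta'=\eta'(n,\eta)>0$ such that the following holds on complete $n$-manifolds with $\ric\ge-\eta's^{-2}$. Let $h:B_{10s}(x)\to\R^n$ be harmonic, with Gram matrix $G_h$ satisfying $\fint_{B_{10s}(x)}|G_h-I|\le\eta'$. Then $B_s(x)$ is $\eta s$-close to a Euclidean $n$-ball, and $dh$ is invertible at every point of $B_s(x)$.
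\end{theorem}

Indeed, Bochner's formula makes $h$ a splitting map on a smaller ball (see \cite{CN}). The first conclusion is then due to Cheeger and Colding, and the second is \cite[Theorem 7.10]{CJN}. We also use volume convergence \cite{Co}, and the fact that locally bounded harmonic functions on a convergent sequence of manifolds subconverge to a harmonic function, locally uniformly and strongly in $W^{1,2}_{\rm loc}$ \cite{AH}.

\subsection{The Gram matrix}
Let $u:N\to\R^n$ be the lift of a harmonic map. Put $k=G-I$ and $J=\sqrt{\det G}$. Bochner's formula reads
\begin{equation}\label{bochner}
\tfrac12\Delta G^{ab}=\langle\nabla du^a,\nabla du^b\rangle+\ric(\nabla u^a,\nabla u^b).
\end{equation}
With \eqref{sub} it gives
\begin{equation}\label{basic}
\|du\|_\infty\le C(n,D)\|du\|_2,\qquad\|\nabla du\|_2\le\|du\|_2 .
\end{equation}
If $\ric\ge-\kappa$, where $0<\kappa\le1$, set
\[
\mu=(\Delta+2\kappa)G,\qquad G_t=e^{2\kappa t}P_tG .
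\]
Then $\mu\ge0$ as a matrix, $\tr\mu\ge2|\nabla du|^2$, and $\partial_tG_t=e^{2\kappa t}P_t\mu\ge0$. By \eqref{smooth},
\begin{equation}\label{gradG}
|\nabla G_s|\le|\nabla G_t|+C\int_s^t\tau^{-1/2}P_{2\tau}\tr\mu\,d\tau\qquad(0\le s<t\le1).
\end{equation}

We measure the error at scale $r$ by
\[
\theta_r(x)=r^2+\sup_{y\in N}e^{-d(x,y)/r}P_{r^2}|k|(y).
\]
Clearly $\theta_r(y)\le e^{d(x,y)/r}\theta_r(x)$. Applying \eqref{harnack} with $t=r^2$ and $s=(\lfloor d/r\rfloor+2)r^2$ gives, for $r\le c(n)$,
\begin{equation}\label{Q}
\theta_r\le r^2+CP_{r^2}Q|k|,\qquad Q=\sum_{j\ge1}e^{-j/4}P_{jr^2}.
\end{equation}
The operator $Q$ is uniformly bounded on $L^p(M)$. Since $|\nabla P_tf|\le e^tP_t|\nabla f|$, it is also uniformly bounded on $W^{1,p}(M)$.

\section{Linear estimates for harmonic maps}

In this section constants depend only on $n$.

\begin{theorem}\label{linear}
There is $\theta_*(n)>0$ such that, if $\bar\theta:=\sup\theta_r\le\theta_*$, then $u:N\to\R^n$ is a diffeomorphism and the following hold for all $x,y\in N$.
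\begin{enumerate}
\item[(a)] $G(x)\le(1+C\theta_r(x))I$.
\item[(b)] $|u(x)-u(y)|\ge\frac14d(x,y)\min\{1,d(x,y)/r\}^{C\bar\theta}$.
\item[(c)] $\A_s|k|(x)\le C\theta_r(x)\log(8r/s)$ for $0<s\le4r$.
\item[(d)] $\A_r(|\nabla du|^p)(x)\le C(2-p)^{-1}(\theta_r(x)/r)^p$ for $1\le p<2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\theta=\theta_r$. Divide distances and $u$ by $r$, which does not change $G$. Now $\ric\ge-\kappa$ with $\kappa=r^2\le\theta$, and we have $P_1|k|\le\theta$ and $\theta(y)\le e^{d(x,y)}\theta(x)$. By \eqref{gauss}--\eqref{harnack},
\begin{equation}\label{top}
|G_t-I|+|\nabla G_t|+|\partial_tG_t|\le C(n,\tau)\theta\qquad(0<\tau\le t\le8).
\end{equation}
Since $G\le G_1$, this proves (a). It also shows that $\xi\cdot u$ is nonconstant for $\xi\ne0$, so $G_t>0$ for $t>0$. Define
\[
m(x,t)=t\,\partial_t\log\det G_t(x),\qquad\text{so that}\qquad 0\le t\,\partial_tG_t\le m\,G_t.
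\]
The main point is to prove $m\le C\theta$. Once $(x,t)$ is fixed, we write
\[
A=G_t(x),\qquad\hat u=A^{-1/2}(u-u(x)),\qquad\hat X=A^{-1/2}XA^{-1/2}\ \text{ for a matrix }X.
\]
Fix $\eta\in(0,1/10)$, to be chosen in terms of $n$. The constants $C,c$ below do not depend on $\eta$.

\smallskip
\textbf{Step 1: Qualitative control.} We claim that, if $\theta_*$ is small, then $m\le\eta$ on $N\times(0,8]$, and for $t\le1$ the map $\hat u$ distorts distances on $\overline{B_{\sqrt t}(x)}$ by at most $\eta\sqrt t$.

Consider a sequence with $\bar\theta\to0$. By Theorem \ref{split}, volume convergence and volume comparison, the manifolds $N$ converge to $\R^n$, and so do all their blow-ups at arbitrary base points. Suppose that the bound on $m$ fails. Let $t\le8$ be the largest time with $\max m(\cdot,t)\ge\eta$, and let $x$ attain the maximum. By \eqref{top}, $t\to0$ and $m(x,t)=\eta$. For $1\le\rho\le t^{-1/2}$ and $y\in B_{\rho\sqrt t}(x)$, \eqref{harnack} gives
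\[
\hat G(y)\le\hat G_{\rho^2t}(y)\le C\hat G_{2\rho^2t}(x)\le C\rho^{2\eta}I.
\]
The bound persists for larger $\rho$, because $G(y)\le4G_1(x)$. After rescaling by $t^{-1/2}$, the maps $\hat u$ therefore subconverge to a harmonic map on $\R^n$ whose gradient grows sublinearly. This limit is linear, so $\hat G$ converges in $L^1_{\rm loc}$ to a constant matrix. By \eqref{gauss}, the growth bound and $\hat G_t(x)=I$, the constant is $I$ and $P_{2t}|\hat G-I|(x)\to0$. Then \eqref{smooth} gives $m(x,t)\to0$, a contradiction.

Once $m\le\eta$ is known, the same argument at arbitrary $(x,t)$ shows that the rescaled maps $\hat u$ subconverge to a linear isometry. This proves the claim. We may also assume that $\theta_*\le\eta$ and that unit balls have volume comparable to $1$.

It follows that $\det G_t(x)\ge ct^\eta$ for $t\le1$. If $\det G(x)=0$ we would have $\det G_t(x)=O(t)$, so $G>0$ everywhere. Hence $\Phi$ is a covering map and $u$ is a diffeomorphism.

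\smallskip
\textbf{Step 2: Oscillation of $G$.} Put
\[
\Lambda=\max\Big\{1,\sup_{x\in N,\,t\le8}\frac{m(x,t)}{\theta(x)}\Big\}<\infty,\qquad b=\min\{\eta,\Lambda\theta\}.
\]
Then $m\le b$, $\theta\le b$ and $b(y)\le e^{d(x,y)}b(x)$. Fix $x$ and $t\le1$, and let $B=B_{\sqrt t}(x)$. We have $\|A^{-1}\|\le2t^{-1/4}$, and $P_s\tr\hat\mu(x)\le Cb(x)s^{-1}(s/t)^{1/4}$ for $t\le s\le8$. Thus \eqref{gradG} for $\hat u$, with \eqref{harnack} and \eqref{top}, gives on $B$
\[
|\nabla\hat G_t|\le C\theta(x)t^{-1/4}+Cb(x)\int_t^1s^{-3/2}(s/t)^{1/4}ds\le Cb(x)t^{-1/2}.
\]
Moreover $\hat G_t-\hat G\ge0$ and $\fint_B\tr(\hat G_t-\hat G)\le C\tr(\hat G_{2t}-\hat G_t)(x)\le Cb(x)$. Therefore
\begin{equation}\label{osc}
\sup_B|\hat G_t-I|+\fint_B|\hat G-I|\le Cb(x).
\end{equation}

For positive definite matrices, let $\varrho(X,Y)$ be the least $s$ with $e^{-s}X\le Y\le e^sX$. This is a distance. Let $\beta$ be the supremum of $b(x)^{-1}\fint_B\varrho(G,A)$ over all $x$ and $t\le1$. It is finite because $M$ is compact. By the triangle inequality, $\varrho(G,A)$ has mean oscillation at most $C\beta b(x)$ on the balls of radius at most $\sqrt t$ centered in $B_{2\sqrt t}(x)$. The John--Nirenberg inequality gives $\fint_B\varrho(G,A)^2\le C\beta^2b(x)^2$.

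Where $\varrho(G,A)\le1$ we have $\varrho(G,A)\le C|\hat G-I|$. By \eqref{osc}, the rest of $B$ has relative volume at most $C\eta$. The Cauchy--Schwarz inequality now yields $\beta\le C+C\sqrt\eta\,\beta$. So $\beta\le C$ if $\eta$ is small, and
\begin{equation}\label{JN}
\fint_B\exp\big(c\,\varrho(G,A)/b(x)\big)\le C .
\end{equation}

Put $j=1+d(x,y)/\sqrt t$. Chaining \eqref{osc} along a geodesic gives $\varrho(G_t(y),A)\le Cj\min\{\eta,e^jb(x)\}$. With \eqref{JN} at $y$, this bounds the average of $\varrho(G,A)^2e^{\varrho(G,A)}$ on $B_{\sqrt t}(y)$ by $Ce^{Cj}b(x)^2$. Summing against the Gaussian bound, we get
\begin{equation}\label{quad}
P_t\big(\varrho(G,A)^2e^{\varrho(G,A)}\big)(x)\le Cb(x)^2 .
\end{equation}
Set $E=\theta(x)+b(x)^2$. Since $|G^{-1}-I|\le C|k|+C\varrho(G,I)^2e^{\varrho(G,I)}$, the case $t=1$ of \eqref{JN} also gives
\begin{equation}\label{inv}
\A_1\big(|G-I|+|G^{-1}-I|\big)(y)\le Ce^{2d(x,y)}E .
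\end{equation}

\smallskip
\textbf{Step 3: A lower bound for the entropy.} Write $\hk_t=\hk_t(x,\cdot)$ and
\[
\mathcal N(t)=-\int_N\hk_t\log \hk_t-\frac n2\log(4\pi et),\qquad\mathcal I(t)=\int_N\frac{|\nabla \hk_t|^2}{\hk_t}.
\]
The Bakry--Qian form of the Li--Yau inequality \cite{BQ,LX} is
\[
|\nabla\log \hk_t|^2-\Big(1+\frac23\kappa t\Big)\partial_t\log \hk_t\le\frac n{2t}+\frac{n\kappa}2\Big(1+\frac{\kappa t}3\Big).
\]
Integrating it against $\hk_t$ gives $\mathcal N'(t)=\mathcal I(t)-n/2t\le n\kappa$ for $t\le1$.

Consider the probability density $q=Z^{-1}\hk_1\circ u^{-1}$ on $\R^n$, where $Z=\int_N\hk_1J$. By \eqref{gauss}, the functions $\hk_1$, $\hk_1|\log \hk_1|$ and $|\nabla \hk_1|^2/\hk_1$ are at most $Ce^{-cd(x,\cdot)^2}$. Changing variables and using \eqref{inv}, we find $Z=1+O(E)$ and
\[
\int q\log q=\int_N\hk_1\log \hk_1+O(E),\qquad
\int\frac{|\nabla q|^2}q\le\frac1Z\int_N\frac{|\nabla \hk_1|^2}{\hk_1}\|G^{-1}\|J\le\frac n2+CE .
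\]
The Euclidean logarithmic Sobolev inequality, in the form
\[
-\int q\log q\ge\frac n2\log\frac{2\pi en}{\int|\nabla q|^2/q},
\]
gives $\mathcal N(1)\ge-CE$. Hence $\mathcal N(t)\ge-CE$ for all $t\le1$.

\smallskip
\textbf{Step 4: An upper bound for the entropy.} The measure $u_*(\hk_t\vol)$ has density $(\hk_t/J)\circ u^{-1}$. Since $u$ is harmonic, its covariance matrix is
\[
2\int_0^tP_sG(x)\,ds\le t\big(A+G_{t/2}(x)\big).
\]
Gaussians maximize entropy for a given covariance, so
\[
2\mathcal N(t)\le\log\det\frac{I+\hat G_{t/2}(x)}2-P_t(\log\det\hat G)(x).
\]
The first term is at most $-\frac12\tr(I-\hat G_{t/2}(x))$. For the second, apply $s\ge e^s-1-s^2e^{|s|}$ to the logarithms of the eigenvalues of $\hat G$. Since $P_t\hat G(x)=e^{-2\kappa t}I$, \eqref{quad} gives $P_t(\log\det\hat G)(x)\ge-CE$. Together with Step 3, this yields
\[
CE\ge\tr\big(I-\hat G_{t/2}(x)\big)\ge\int_{t/2}^tP_s\tr\hat\mu(x)\,ds\ge c\,m(x,t/2).
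\]
The last inequality uses \eqref{harnack} and $G_{t/2}(x)\ge A/2$. Now $E\le(1+\eta\Lambda)\theta(x)$, and times in $[1/2,8]$ are covered by \eqref{top}. Thus $\Lambda\le C+C\eta\Lambda$. We fix $\eta$ so small that this implies $\Lambda\le C$. Then $m\le b\le C\theta$.

\smallskip
\textbf{Step 5: Conclusion.} We now have $\varrho(G_t(x),I)\le C\theta(x)\log(2/t)$ for $t\le1$. Since $|k|\le C\varrho(G,I)$, \eqref{JN} gives (c) for $s\le1$. The case $1\le s\le4$ is immediate from the definition of $\theta$.

If $d=d(x,y)\le1$, Step 1 with $t=d^2$ gives $|u(x)-u(y)|\ge\frac34d^{1+C\bar\theta}$. In particular the connected set $u^{-1}(B_{3/4}(u(x)))$ lies in $B_1(x)$. If $d>1$, it follows that $\ell=|u(x)-u(y)|\ge3/4$. Subdividing the segment from $u(x)$ to $u(y)$ then gives $d\le2\ell+1\le4\ell$. This proves (b).

For (d), write $\theta=\theta(x)$ and $\mathcal M=\sup_{s\le2}P_s\tr\mu$. On $B_1(x)$ we have $P_s\tr\mu\le C\theta/s$ for $s\le8$. As in Hedberg's inequality for Riesz potentials, \eqref{gradG} gives
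\[
|\nabla G|\le C\theta+C\int_0^1s^{-1/2}\min\{\mathcal M,\theta/s\}\,ds\le C\theta+C\sqrt{\theta\mathcal M}.
\]
The part of $\tr\mu$ outside $B_2(x)$ contributes at most $CP_4\tr\mu\le C\theta$ to $\mathcal M$. The part inside has mass at most $C\theta$, and its contribution is dominated by its Hardy--Littlewood maximal function. Hence $\vol(B_1(x)\cap\{|\nabla G|>\sigma\})\le C\theta^2/\sigma^2$, and
\[
\int_{B_1(x)}|\nabla G|^p\le C\theta^p/(2-p).
\]
Where $G\ge I/2$ we have $|\nabla du|\le C|\nabla G|$, because
\[
2\nabla du^a(\nabla u^b,\nabla u^c)=\langle\nabla G^{ab},\nabla u^c\rangle+\langle\nabla G^{ac},\nabla u^b\rangle-\langle\nabla G^{bc},\nabla u^a\rangle .
\]
The rest of $B_1(x)$ has volume at most $Ce^{-c/\theta}$ by \eqref{JN}, and $\int_{B_1(x)}|\nabla du|^2\le C\theta$. By H\"older's inequality, its contribution to $\int|\nabla du|^p$ is at most
\[
C\theta^{p/2}e^{-c(2-p)/\theta}\le C\theta^p/(2-p),
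\]
where we used $e^{-z}\le z^{-p/2}$. Scaling back proves (d).
\end{proof}

\section{From distances to the Gram matrix}

In this section we assume the hypotheses of Theorem \ref{main}(2), with $T=\R^n/\Gamma$. Constants depend on $n,D,v$, and $\e$ is small. The injectivity radius of $T$ is at least some $\iota(n,D,v)>0$.

\begin{proposition}\label{weak}
There is a harmonic diffeomorphism $\Phi:M\to T$ such that
\[
\big\|P_{r^2}|k|\big\|_2\le Cr^2\quad\text{for }r=\e^{2/5},\qquad
\big\|P_{r^2}|k|\big\|_\infty\le Cr^2\quad\text{for }r=\e^{1/3},
\]
and $\sup\theta_r\le\theta_*$ for both values of $r$.
\end{proposition}

We write $[f]=\sup\A_{\sqrt\e}|f|$. By a covering argument, $\A_s|f|+P_{s^2}|f|\le C[f]$ for $\sqrt\e\le s\le4$. In particular $\|f\|_1\le C[f]$.

\subsection{The eikonal equation}
\begin{lemma}\label{eikonal}
There is a smooth map $M\to T$ that distorts distances by at most $C\e$ and whose lift $V:N\to\R^n$ satisfies $|dV|+|\Delta V|\le C$. For each unit vector $\xi\in\R^n$ there is a $C$-Lipschitz function $w_\xi$ on $M$ such that
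\[
|\nabla(\xi\cdot V+w_\xi)|^2=1+e_\xi,\qquad\|w_\xi\|_\infty+[|\nabla w_\xi|^2]+[e_\xi]\le C\e .
\]
In particular $k_V=(\langle dV^a,dV^b\rangle)_{ab}-I$ satisfies $[|k_V|^2]\le C\e$.
\end{lemma}

\begin{proof}
Average a Gromov--Hausdorff approximation with a partition of unity subordinate to $\e$-balls. This gives a smooth $C\e$-approximation $M\to T$, with lift $F:N\to\R^n$. Lifting geodesics of length at most $\iota/2$ and concatenating, we obtain two facts:
\begin{itemize}
\item $|F(y)-F(x)|\le(1+C\e)d(x,y)+C\e$ for all $x,y$;
\item for each $x$ and $|z|\le2$ there is $y$ with $d(x,y)\le|z|+C\e$ and $|F(y)-F(x)-z|\le C\e$.
\end{itemize}
For $1\le\tau\le2$ consider the Hopf--Lax function
\[
f_\tau(x)=\min_{y\in N}\Big\{\xi\cdot F(y)+\frac{d(x,y)^2}{2\tau}\Big\}+\frac\tau2 .
\]
The difference $f_\tau-\xi\cdot F$ descends to $M$. The two facts, with $z=-\tau\xi$, give $|f_\tau-\xi\cdot F|\le C\e$. The minimizers lie at bounded distance from $x$. Hence $f_\tau$ is $C$-Lipschitz and, by Laplacian comparison, $\Delta f_\tau\le C$ as a distribution. The Hamilton--Jacobi equation says that $|\nabla f_\tau|^2=1-2\partial_\tau f_\tau$ almost everywhere. Therefore
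\begin{equation}\label{HJ}
\int_1^2|\nabla f_\tau|^2d\tau=1+O(\e).
\end{equation}

Solve $V-\e\Delta V=F$ with $V-F$ defined on $M$. Since $(1-\e\Delta)(f_\tau-\xi\cdot V)\ge-C\e$, the maximum principle gives $\xi\cdot V\le\xi\cdot F+C\e$ for all $\xi$. So $|V-F|\le C\e$ and $|\Delta V|\le C$. The bound $|dV|\le C$ follows from $V=P_1V-\int_0^1P_s\Delta V\,ds$ and \eqref{smooth}.

The function $z_\tau=f_\tau-\xi\cdot V$ satisfies $|z_\tau|\le C_1\e$ and $\Delta z_\tau\le C$. Test the latter inequality with $(C_1\e-z_\tau)\chi^2$, where $\chi$ is a cutoff at scale $\sqrt\e$. This gives $[|\nabla z_\tau|^2]\le C\e$. Put $w_\xi=\int_1^2z_\tau\,d\tau$. By \eqref{HJ},
\[
|\nabla(\xi\cdot V+w_\xi)|^2=1+O(\e)-\int_1^2|\nabla(z_\tau-w_\xi)|^2d\tau,
\]
which proves the bound on $e_\xi$. Finally $|k_V(\xi,\xi)|\le C|\nabla w_\xi|+|e_\xi|$ and $e_\xi$ is bounded, so the last assertion follows by polarization.
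\end{proof}

\subsection{The harmonic representative}
Let $a:M\to\R^n$ solve $\Delta a=\Delta V$ with $\int a=0$. Then $u=V-a$ is the lift of a harmonic map $\Phi:M\to T$. Put $W=|k|^2+|\nabla a|^2$.

\begin{lemma}\label{rep}
We have $|du|\le C$, $\|W\|_1\le C\e$ and $[W]\le C\e^{9/10}$. The map $\Phi$ is a diffeomorphism, and
\begin{equation}\label{preimage}
u^{-1}\big(B_\sigma(u(x))\big)\subset B_{4\sigma}(x)\qquad\text{for }\sigma\ge\sqrt\e .
\end{equation}
\end{lemma}

\begin{proof}
Orient $N$, and let $O^+$ and $O^-$ be the sets of linear isometries $T_yN\to\R^n$ that preserve and reverse orientation. Let $\tilde V$ be the harmonic replacement of $V$ on $B_{10\sqrt\e}(x)$. Since $|\Delta V|\le C$, the Dirichlet Poincar\'e inequality gives $\fint|dV-d\tilde V|^2\le C\e$ on this ball. By Theorem \ref{split}, $\det d\tilde V$ has a constant sign on $B_{\sqrt\e}(x)$. For this sign, $\fint_{B_{\sqrt\e}(x)}\dist(dV,O^\pm)^2\le C\e$. Comparing overlapping balls shows that the sign does not depend on $x$. Deck transformations preserve $dV$, so they preserve the orientation. We may thus orient $M$ so that $[\dist(dV,O^+)^2]\le C\e$.

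Define vector fields $Y^i$ by
\[
\langle Y^i,\nabla f\rangle\,d\!\vol=dV^1\wedge\dots\wedge df\wedge\dots\wedge dV^n,
\]
with $df$ in the $i$th place. They are divergence free, and they equal $\nabla V^i$ where $dV\in O^+$. Hence $\Delta a=\Div X$, where $X=\nabla V-Y$ satisfies $[|X|^2]\le C\e$. In particular $\|\nabla a\|_2^2\le C\e$.

Let $\mathcal E(s)=\sup\A_s(|\nabla a|^2)$. By \eqref{ultra}, $\mathcal E(1)\le C\e$. Compare $a$ with its harmonic replacement on a ball of radius $s\in[\sqrt\e,1]$, and apply the mean value inequality to the squared gradient of the replacement. For $0<\vartheta<1/2$ this gives
\[
\mathcal E(\vartheta s)\le C_0\mathcal E(s)+C\vartheta^{-n}\e,\qquad C_0=C_0(n).
\]
Fix $\vartheta$ with $2C_0\le\vartheta^{-1/5}$ and iterate. We get $\mathcal E(s)\le C\e s^{-1/5}$ for $\sqrt\e\le s\le1$. By \eqref{basic} we have $|du|\le C$, so $|k|\le|k_V|+C|\nabla a|$. The bounds on $W$ follow.

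Consequently
\begin{equation}\label{small}
\sup\theta_r\le r^2+C\e^{9/20}\le\theta_*\qquad(\sqrt\e\le r\le\e^{1/3}).
\end{equation}
Theorem \ref{linear} with $r=\sqrt\e$ shows that $u$ is a diffeomorphism and gives \eqref{preimage}. Since $a$ is $C$-Lipschitz and $\|a\|_2\le C\sqrt\e$, the norm $\|a\|_\infty$ is small. If $\Phi(x)=\Phi(y)$, then $d_M(x,y)\le C\e+2\|a\|_\infty$. The values of $u$ at nearest lifts of $x$ and $y$ then differ by a lattice vector shorter than $\iota$. That vector is zero, so $x=y$.
\end{proof}

In particular $c\le\vol(M)\le C$.

\subsection{Averaging over directions}
Identify $M$ with $T$ by $\Phi$, and let $\partial$ denote flat derivatives on $T$. For a function $f$ on $M$, let $f^\sharp=f/J$ be the density of $\Phi_*(f\vol)$. By \eqref{preimage}, the averages of $|f^\sharp|$ on Euclidean balls of radius at least $\sqrt\e$ are at most $C[f]$. Let $\varphi\ge0$ be a smooth mollifier supported in $B_{1/2}(0)$, let $\psi=\varphi*\varphi$, and write $\varphi_\sigma,\psi_\sigma$ for their rescalings of integral one.

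\begin{lemma}\label{average}
For $\sqrt\e\le\sigma\le1$,
\begin{align*}
\|\psi_\sigma*k^\sharp\|_{L^2(T)}&\le C\e\sigma^{-1/2}+C\e^{9/10},\\
\|\psi_\sigma*k^\sharp\|_{L^\infty(T)}&\le C\e\sigma^{-1}+C\e^{9/10}\log(2/\sigma).
\end{align*}
\end{lemma}

\begin{proof}
Harmonicity of $u$ means that $G^\sharp=k^\sharp+1^\sharp I$ is divergence free on $T$. Also $J^\sharp=1$ and $J=1+\frac12\tr k+O(|k|^2)$. Hence
\begin{equation}\label{gauge}
\Div\big(k^\sharp-\tfrac12(\tr k^\sharp)I-E_0I\big)=0,\qquad|E_0|\le CW^\sharp .
\end{equation}
The singular value decomposition gives $|du^*-J\,du^{-1}|\le C|k|$. So for every Lipschitz function $f$ and unit vector $\xi$,
\[
|\langle\nabla(\xi\cdot u),\nabla f\rangle-J\partial_\xi f|\le C|k||\nabla f|.
\]
Put $S=k_V^\sharp$. From $V=u+a$ and Lemma \ref{eikonal} we obtain
\begin{align}
S&=k^\sharp+\partial a+(\partial a)^T+E_1,&|E_1|&\le CW^\sharp,\label{S1}\\
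S(\xi,\xi)&=-2\partial_\xi w_\xi+E_\xi,&|E_\xi|&\le C\big(|e_\xi|+|\nabla w_\xi|^2+W^{1/2}|\nabla w_\xi|\big)^\sharp.\label{S2}
\end{align}
The averages of $|E_0|,|E_1|,|E_\xi|$ on balls of radius at least $\sqrt\e$ are at most $C\e^{9/10}$. The Cauchy--Schwarz inequality gives the finer bound $\varphi_\sigma*|E_\xi|\le C\e+C\sqrt\e\,(\varphi_\sigma*W^\sharp)^{1/2}$. Since $\|W\|_1\le C\e$, it follows that
\begin{equation}\label{fine}
\|\varphi_\sigma*E_\xi\|_{L^2(T)}\le C\e .
\end{equation}

In the rest of this proof hats denote Fourier coefficients at a frequency $\zeta\in2\pi\Gamma^*$. By \eqref{S1} and \eqref{S2}, the mean of $k^\sharp$ is $O(\e^{9/10})$. Let $\zeta\ne0$; then $|\zeta|\ge c$ by the diameter bound. Put $\nu=\zeta/|\zeta|$, and let $\Pi$ be the projection onto $\nu^\perp$. Equation \eqref{S1} determines the $\nu^\perp$ block of $\widehat{k^\sharp}$, and \eqref{gauge} determines the rest:
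\begin{equation}\label{symbol}
\widehat{k^\sharp}=Z+(\tr Z+2\widehat{E_0})\,\nu\otimes\nu,\qquad Z=\Pi(\widehat S-\widehat{E_1})\Pi .
\end{equation}

Consider the band of unit vectors $\xi=(e+\tau\nu)/\sqrt{1+\tau^2}$, where $e\perp\nu$ is a unit vector and $|\tau|\le(1+|\zeta|)^{-1}$. On this band $|\xi\cdot\zeta|\le1$, so $|\widehat S(\xi,\xi)|\le2|\widehat{w_\xi}|+|\widehat{E_\xi}|$. The function $\widehat S(e+\tau\nu,e+\tau\nu)$ is a quadratic polynomial in $\tau$. Its mean square on a symmetric interval is therefore at least $c|\widehat S(e,e)|^2$. Integrating over the band gives
\[
\frac{|\Pi\widehat S\Pi|^2}{1+|\zeta|}\le C\int_{\mathbb S^{n-1}}\big(|\widehat{w_\xi}|^2+|\widehat{E_\xi}|^2\big)\,d\xi .
\]
Moreover $(1+|\zeta|)|\widehat\psi(\sigma\zeta)|^2\le C\sigma^{-1}|\widehat\varphi(\sigma\zeta)|^2$. By Parseval's identity and \eqref{fine},
\[
\sum_{\zeta\ne0}|\widehat\psi(\sigma\zeta)|^2\,|\Pi\widehat S\Pi|^2\le C\e^2/\sigma .
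\]
The terms $E_0,E_1$ in \eqref{symbol} contribute at most $C\e^{9/10}$ to the $L^2$ norm. This proves the first estimate.

For the second, note that the multipliers in \eqref{symbol} are smooth and homogeneous of degree zero. Multiply them by $\widehat\psi(\sigma\zeta)$ and decompose them into smooth dyadic pieces with $|\zeta|\sim2^j\ge c$. The corresponding kernels on $\R^n$ satisfy
\[
|K_j(x)|+2^{-j}|\partial K_j(x)|\le C(1+2^j\sigma)^{-n-2}\,2^{jn}(1+2^j|x|)^{-n-1}.
\]
By \eqref{S2} and polarization, each entry of $S$ is a fixed finite combination of terms $\partial_\xi w_\xi$ and $E_\xi$. So the $j$th piece of $\psi_\sigma*k^\sharp$ is bounded by $C(1+2^j\sigma)^{-2}(2^j\e+\e^{9/10})$. Summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
Let $(r,q)$ be $(\e^{2/5},2)$ or $(\e^{1/3},\infty)$. Put $t=r^2$ and $H=\|P_t|k|\|_q$. With $\kappa=1$, \eqref{smooth} gives $P_t\tr\mu\le C+Ct^{-1}P_{2t}|k|$ and $|\nabla G_t|\le Cr^{-1}P_{2t}|k|$. Apply $P_t$ to \eqref{gradG} with $s=0$ and take norms. This yields
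\begin{equation}\label{cacc}
r\,\big\|P_t|\nabla k|\big\|_q\le C(H+r^2).
\end{equation}

Let $\sigma=\gamma r$, where $\gamma\le1/4$ is a constant to be chosen. For small $\e$ we have $\sigma\ge\sqrt\e$. Now
\[
(\psi_\sigma*k^\sharp)(u(x))=\int_N\psi_\sigma(u(x)-u(y))\,k(y)\,d\!\vol(y).
\]
The weight in this integral is at most $C\sigma^{-n}$ and is supported in $B_{4\sigma}(x)$. Its integral is at least $c$, because $J\le C$. The Poincar\'e inequality therefore gives
\[
\A_{4\sigma}|k|\le C|\psi_\sigma*k^\sharp|\circ u+C\sigma\A_{4\sigma}|\nabla k| .
\]
Since $\A_{4\sigma}J\ge1-C[k]\ge1/2$, \eqref{fubini} gives $P_t|k|\le CP_{2t}(J\A_{4\sigma}|k|)$. We also have $\|J\,(f\circ u)\|_q\le C\|f\|_{L^q(T)}$ and $\A_{4\sigma}|\nabla k|\le CP_{16\sigma^2}|\nabla k|$. Combining these with \eqref{cacc}, we obtain
\[
H\le C\|\psi_\sigma*k^\sharp\|_{L^q(T)}+C\gamma(H+r^2),
\]
with $C$ independent of $\gamma$. Fix $\gamma$ with $C\gamma\le1/2$. Then Lemma \ref{average} gives $H\le Cr^2$ in both cases. The last assertion is \eqref{small}.
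\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of (1)]
Constants now depend on $n,D,p$. Choose $r$ with $r^2=\omega_{n,p}(\delta)$, and put $h=Q|k|$. By \eqref{basic} and the Poincar\'e inequality, $\|h\|_p+\|\nabla h\|_p\le C\delta$. By \eqref{smooth} and \eqref{ultra},
\begin{equation}\label{potential}
P_{r^2}h\le C\delta+\int_{r^2}^1|\Delta P_sh|\,ds\le C\delta+C\int_{r^2}^1s^{-1/2}P_{2s}|\nabla h|\,ds .
\end{equation}
Since $P_{2s}|\nabla h|\le C\delta s^{-n/2p}$, \eqref{Q} gives $\bar\theta=\sup\theta_r\le Cr^{2-1/p}\log(1/r)$. So Theorem \ref{linear} applies for small $\delta$. Thus $\Phi$ is a covering map and $\Phi'$ is a $2$-Lipschitz diffeomorphism.

Call a curve $\gamma:[0,\ell]\to M$ \emph{straight} if $\ell\le2D$ and $d_M(\gamma(t),\gamma(t'))\ge|t-t'|/2$ for all $t,t'$. We claim that every straight curve satisfies
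\begin{equation}\label{trace}
\|\theta_r\circ\gamma\|_{L^p(0,\ell)}\le Cr^2 .
\end{equation}
By \eqref{ultra}, $\vol(M)\int_0^\ell \hk^M_s(\gamma(t),y)\,dt\le Cs^{-(n-1)/2}$. Jensen's inequality then gives $\|(P_sf)\circ\gamma\|_{L^p}\le Cs^{-(n-1)/2p}\|f\|_p$. Hence \eqref{potential} yields
\[
\|(P_{r^2}h)\circ\gamma\|_{L^p}\le C\delta\Big(1+\int_{r^2}^1s^{-\frac12-\frac{n-1}{2p}}ds\Big).
\]
This is at most $Cr^2$ unless $(n,p)=(3,2)$. In that case we use
\[
\|(\Delta P_sh)\circ\gamma\|_{L^2}\le Cs^{-1/2}\|\Delta P_{s/2}h\|_2,\qquad\int_0^\infty\|\Delta P_{s/2}h\|_2^2\,ds=\|\nabla h\|_2^2 .
\]
The first inequality in \eqref{potential} and the Cauchy--Schwarz inequality give the bound $C\delta\sqrt{\log(1/r)}\le Cr^2$. This proves \eqref{trace}.

Integrating Theorem \ref{linear}(a) along a minimizing geodesic gives
\[
d_{T'}(\Phi'(x),\Phi'(y))\le d_M(x,y)+Cr^2.
\]

For the reverse inequality, let $\alpha=(p-1)/2p$, and let $f=(\|d(u^{-1})\|-1)^+$ on $\R^n$. Then $(f\circ u)J\le C|k|$. Let $z\in N$ and $0<\sigma\le r$. If $\delta$ is small, Theorem \ref{linear}(b) shows that $u^{-1}(B_\sigma(u(z)))\subset B_\rho(z)$, where $\rho=4\sigma(r/\sigma)^{\alpha/2n}\le4r$. By Theorem \ref{linear}(c),
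\begin{equation}\label{pencil}
\fint_{B_\sigma(u(z))}f\le C(\rho/\sigma)^n\A_\rho|k|(z)\le C\theta_r(z)(r/\sigma)^\alpha .
\end{equation}
Let $c_0:[0,\ell]\to\R^n$ lift a unit speed minimizing geodesic from $\Phi'(x)$ to $\Phi'(y)$. The curve $\gamma=u^{-1}\circ c_0$ projects to a straight curve. For $w$ in the unit ball of $\R^n$, put
\[
c_w(t)=c_0(t)+\sigma(t)w,\qquad\sigma(t)=r\min\{t,\ell-t\}/2D .
\]
The Euclidean length of $c_w$ is at most $\ell+Cr^2$, because the terms linear in $w$ cancel between its two halves. Therefore
\[
d_M(x,y)\le\operatorname{length}(u^{-1}\circ c_w)\le\ell+Cr^2+2\int_0^\ell f(c_w(t))\,dt .
\]
Average over $w$. The function $(r/\sigma(t))^\alpha$ is bounded in $L^{p/(p-1)}(0,\ell)$. So \eqref{pencil}, H\"older's inequality and \eqref{trace} give $d_M(x,y)\le\ell+Cr^2$.
\end{proof}

\begin{proof}[Proof of (2)]
Take $\Phi$ from Proposition \ref{weak}. For $r=\e^{2/5}$ we have $\|k\|_1=\|P_{r^2}|k|\|_1\le Cr^2$, and $\|\theta_r\|_2\le Cr^2$ by \eqref{Q}. For $p<2$, \eqref{fubini} and Theorem \ref{linear}(d) give
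\[
\fint_M|\nabla du|^p\le C\fint_M\A_r(|\nabla du|^p)\le\frac C{2-p}\fint_M\Big(\frac{\theta_r}r\Big)^p\le\frac{C\e^{2p/5}}{2-p}.
\]
This proves \eqref{hess} when $2-p\ge\e^{4/5}$. Otherwise the fraction in \eqref{hess} is at least $1/2$, and \eqref{basic} suffices.

For $r=\e^{1/3}$ we have $\sup\theta_r\le C\e^{2/3}$. So \eqref{holder} follows from Theorem \ref{linear}(a) and (b).
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
Let $g_0$ be the flat metric of the standard torus. All the examples depend on a small parameter $r$.

\begin{proof}[Proof of (1)]
Any four points of a flat torus satisfy
\begin{equation}\label{four}
\sum_{1\le i<j\le3}d(x_i,x_j)^2\le3\sum_{i=1}^3d(o,x_i)^2,
\end{equation}
as one sees by lifting each $x_i$ as close as possible to a lift of $o$. Fix a small equilateral triangle $x_1x_2x_3$ with center $o$ in the standard torus, so that equality holds. We shorten the segment $[o,x_1]$.

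For $n\ge3$ use coordinates $(y,z)\in\R^{n-1}\times\R$, and place $[o,x_1]$ on the axis $\{y=0\}$. Put
\begin{equation}\label{string}
g=e^{2\phi}dz^2+e^{-2\phi/(n-2)}|dy|^2,\qquad\phi=-c_0r^2\chi(y).
\end{equation}
This is a bounded curvature relative of the drawstrings of \cite{LNN,KX}. Here $0\le\chi\le1$, $\chi(0)=1$ and $|\partial^j\chi|\le Cr^{-j}$ for $j=1,2$. We take $\chi$ supported in $\{|y|\le r\}$, so that $\|\partial\phi\|_p\le Cr^{1+(n-1)/p}$. If $(n,p)=(3,2)$, we take instead a logarithmic cutoff between the radii $r$ and $\sqrt r$, so that $\|\partial\phi\|_2\le Cr^2/\sqrt{\log(1/r)}$.

For $n=2$ put $g=e^{2\phi}g_0$ with $\phi=-c_0r^2\chi$. Here $\chi\ge0$ is a fixed bump at the midpoint of $[o,x_1]$, supported away from the other five segments joining the four points.

For small $c_0$ we have $\ric\ge-1$. As $r\to0$, $g\to g_0$ in $C^1$. By elliptic estimates, the harmonic map homotopic to the identity has the form $\mathrm{id}+w$, with $\|w\|_{W^{2,p}}\le C\|\partial\phi\|_p$ and $w\to0$ in $C^1$. After normalization it satisfies $\|\nabla d\Phi\|_p\le C\|\partial\phi\|_p$. This is at most $\delta$ if $r^2$ is a small multiple of $\omega_{n,p}(\delta)$.

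The distance from $o$ to $x_1$ decreases by at least $cr^2$. For the other five pairs, the minimizing $g$-geodesics converge to the straight segments. The geodesics and the segments both spend length $o(1)$ in the support of $\phi$, so these five distances change by $o(r^2)$. Hence \eqref{four} fails by $cr^2$ in $(M,g)$, and $d_{GH}(M,T)\ge cr^2$ for every flat torus $T$.
\end{proof}

For (2) and (3) we use metrics $g=e^{2\phi}g_0$ on $\R^2/\Z^2$ and take the product with $\R^{n-2}/\Z^{n-2}$. The harmonic $1$-forms are then exactly those with constant coefficients. On the surface the Gauss curvature is $-e^{-2\phi}\Delta_0\phi$, and
\begin{equation}\label{conf}
|\nabla dx_1|_g=\sqrt2\,e^{-2\phi}|\partial\phi| .
\end{equation}
Let $U$ be a radial mollification of $-\log|x|$ that equals $-\log|x|$ for $|x|\ge1$, and put $U_s(x)=U(x/s)-\log s$. Then $f=U_{1/2}-U$ is smooth, nonnegative and supported in the unit disc, and
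\begin{equation}\label{tele}
\sum_{l=0}^{L-1}f(2^lx)=U_{2^{-L}}(x)-U(x).
\end{equation}
The Laplacian of this sum is bounded above independently of $L$.

We place copies of \eqref{tele} on a curved lattice, chosen so that straight lines do not resonate with it. The map $\Theta(x)=(|x|^2,\sqrt2|x|^2+x_2)$ embeds the half-plane $\{x_1>0\}$ in $\R^2$. Fix $\chi\in C_c^\infty((0,1)^2)$ with $0\le\chi\le1$ and $\chi=1$ on some disc. Put $\chi_1=\chi|\det d\Theta|$ and $\mathcal Z=\Theta^{-1}(r\Z^2)\cap\operatorname{supp}\chi$. The set $\mathcal Z$ is $cr$-separated.

\begin{lemma}\label{vdc}
For $h\in C_c^\infty(\R^2)$, small $r$, $0<s\le1$ and every segment $I$,
\[
\Big|\int_I\Big(\sum_{z\in\mathcal Z}\chi(z)\,h\Big(\frac{x-z}{rs}\Big)-s^2\chi_1(x)\int h\Big)\Big|\le C(h)\sqrt{rs}.
\]
\end{lemma}

\begin{proof}
Put $H_x(y)=\chi(z)h((x-z)/rs)$, where $z=\Theta^{-1}(\Theta(x)+rsy)$. This function is supported in $\{|y|\le C\}$, and its derivatives in $(x,y)$ are bounded independently of $r$ and $s$. By Poisson summation, the sum over $\mathcal Z$ equals
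\[
s^2\sum_{m\in\Z^2}e^{2\pi i\,m\cdot\Theta(x)/r}\int H_x(y)e^{2\pi is\,m\cdot y}\,dy .
\]
The term $m=0$ is $s^2\chi_1(x)\int h+O(rs)$. For $m\ne0$, the integral and its $x$-derivative are $O((1+s|m|)^{-3})$. Along any line, $m\cdot\Theta$ has second derivative $2\alpha_m$, where $\alpha_m=m_1+\sqrt2m_2$. By van der Corput's lemma, the $m$th term contributes at most $Cs^2(1+s|m|)^{-3}\sqrt{r/|\alpha_m|}$. The numbers $\alpha_m$ with $|m|\le\rho$ are $c/\rho$-separated, so $\sum_{0<|m|\le\rho}|\alpha_m|^{-1/2}\le C\rho^{3/2}$. Dyadic summation gives the bound $Cs^2\sqrt r\,s^{-3/2}$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $\beta=c_0r^2$, let $L$ be large in terms of $r$, and put
\[
\phi=\beta\sum_{l=0}^{L-1}F_l,\qquad F_l(x)=\sum_{z\in\mathcal Z}\chi(z)f\Big(\frac{2^l(x-z)}r\Big)-4^{-l}\chi_1(x)\int f,
\]
extended periodically. We have $\phi\ge-C\beta$, and $\Delta_0\phi\le Cc_0$ by \eqref{tele}. So the curvature is at least $-1$ if $c_0$ is small. The area is $1+O(\beta)$.

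We first estimate distances. Choose $l_0$ with $2^{-l_0}$ comparable to $\sqrt r$, and let $\phi_0=\beta\sum_{l<l_0}F_l$. Then $|\phi_0|\le Cr^2\log(1/r)$. Apply Lemma \ref{vdc} to $f$ and to $\partial f$. On segments $I$ of length at most $10$, this gives
\begin{equation}\label{xray}
\Big|\int_I\phi_0\Big|\le Cr^{5/2},\qquad\Big|\int_I\partial\phi_0\Big|\le Cr^{3/2}\,2^{l_0/2}\le Cr^{5/4}.
\end{equation}
We have $\phi-\phi_0\ge-Cr^3$ everywhere. Outside the disjoint discs of radius $\rho=2^{-l_0}r$ about $\mathcal Z$, we have $\phi-\phi_0\le0$. On the disc about $z$, we have $e^{\phi-\phi_0}-1\le C\beta(\rho/|x-z|)^{1/2}$. A segment $I$ meets at most $C/r$ discs, so its $g$-length is at most
\[
\int_Ie^{\phi_0}+C\beta\rho/r\le|I|+Cr^{5/2}.
\]

For the lower bound, lift a minimizing $g$-geodesic, and choose Euclidean coordinates $y$ in which its ends are $0$ and $(\ell,0)$. It stays in $\{|y|\le3\}$. There, by \eqref{xray}, the function $w(y)=y_1+\int_0^{y_1}\phi_0(t,y_2)\,dt$ satisfies
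\[
|\partial w|^2\le(1+\phi_0)^2+Cr^{5/2}\le(1+Cr^{5/2})e^{2\phi},\qquad w(\ell,0)-w(0)\ge\ell-Cr^{5/2}.
\]
So the geodesic has length at least $\ell-Cr^{5/2}$. Hence $|d_g-d_{g_0}|\le Cr^{5/2}$, and the same holds on the product. We take $r=c\e^{2/5}$.

At least $cr^{-2}$ points $z\in\mathcal Z$ have $\chi(z)=1$. About each of them consider the annulus $2^{-L}r\le t=|x-z|\le c_1r$, where $c_1$ is a small constant. These annuli are disjoint. On each, $\phi=\beta\log(r/t)+O(\beta)$ and $|\partial\phi|\ge\beta/2t$. If $2^{-L}\le c_1e^{-1/\beta}$, then \eqref{conf} gives, for all $p\in[1,2]$,
\[
\fint_M|\nabla dx_1|^p\ge cr^{-2}\int_{2^{-L}r}^{c_1r}\Big(\frac\beta t\Big)^p\Big(\frac tr\Big)^{2\beta}t\,dt\ge\frac{c\,r^p}{2-p+2\beta}.
\]
Finally, let $\Phi$ be harmonic with $\fint G\ge aI$. The forms $du^1,\dots,du^n$ are a basis of the harmonic $1$-forms, so $dx_1=\xi\cdot du$ for some $\xi$. We have $a|\xi|^2\le\fint|dx_1|^2\le2$. Thus $|\nabla d\Phi|\ge\sqrt{a/2}\,|\nabla dx_1|$, which finishes the proof.
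\end{proof}

\begin{proof}[Proof of (3)]
Let $\beta=c_0r^2$ and $|x_0|=3r$, and put
\[
\phi(x)=\beta(U_{2^{-L}}-U)(x/r)-\beta f((x-x_0)/r).
\]
Again the curvature is at least $-1$. Segments are lengthened by at most $C\beta r$. The metric is shortened only in one disc of radius $r$, by a factor $1-O(\beta)$. Hence $|d_g-d_{g_0}|\le Cr^3$, and we take $r=c\e^{1/3}$.

A harmonic diffeomorphism onto $\R^n/\Z^n$ is affine, with linear part in $GL(n,\Z)$. Its Lipschitz constant is therefore at least $e^{-\phi(x_0)}=2^\beta\ge1+c\e^{2/3}$. If it is $2$-Lipschitz, its linear part has norm at most $2$. On the other hand, $d_g(0,x)\ge cr^\beta|x|^{1-\beta}$ when $|x|=2^{-L}r$. For $L$ large, the exponent on the left of \eqref{holder} must therefore be at least $1+\beta/2$.
\end{proof}

\subsection{Proof of Theorem \ref{lambda} and Corollary \ref{scalar}}

\begin{proof}[Proof of Theorem \ref{lambda}]
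Write $\lambda=\lambda(M)$ and fix a spin structure on $M$. For some flat Hermitian line bundle, the twisted Dirac operator $\mathcal D$ has a nontrivial kernel. For even $n$ this is Lusztig's family index argument \cite{Lu}: the Chern character of the index bundle over the dual torus is $\pm$ the top class. For odd $n$, apply this to $M\times\mathbb S^1$ and separate variables.

For any twisted spinor $\chi$, the twistor decomposition gives the refined Kato inequality $|\nabla|\chi||\le\sqrt{1-1/n}\,|\nabla\chi|+|\mathcal D\chi|/n$. The Lichnerowicz formula and the definition of $\lambda$ give
\[
\|\mathcal D\chi\|_2^2\ge\|\nabla\chi\|_2^2-\|\nabla|\chi|\|_2^2+\tfrac\lambda4\|\chi\|_2^2.
\]
Combining the two, we get
\begin{equation}\label{dirac}
\|\nabla\chi\|_2^2\le C\|\mathcal D\chi\|_2^2-\tfrac n2\lambda\|\chi\|_2^2 .
\end{equation}
Let $\mathcal D\psi=0$ and $\|\psi\|_2=1$. Then \eqref{dirac} gives $\lambda\le0$ and $\|\nabla\psi\|_2^2\le C|\lambda|$. Let $\alpha=du^a$. By \eqref{sub} and \eqref{basic}, $|\psi|+|\alpha|\le C$. Since $\alpha$ is harmonic, $\mathcal D(\alpha\cdot\psi)=-2\nabla_{\alpha}\psi$. Applying \eqref{dirac} to $\alpha\cdot\psi$, we obtain
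\[
\fint|\psi|^2|\nabla\alpha|^2\le C|\lambda| .
\]

To remove the weight, put $\eta=1-|\psi|$. By the Poincar\'e inequality,
\[
\|\eta\|_2^2=2(1-\|\psi\|_1)\le2(1-\|\psi\|_1^2)\le C\|\nabla\psi\|_2^2.
\]
Testing Bochner's formula for $\alpha$ with $\eta^2$ gives
\[
\fint\eta^2|\nabla\alpha|^2\le C\fint(\eta^2+|\nabla\eta|^2)|\alpha|^2\le C|\lambda| .
\]
Since $|\psi|^2+\eta^2\ge1/2$, the upper bound follows.

For the lower bound, regard $\ric+g\ge0$ as an endomorphism. Put $X=du$ and $H^{ab}=\langle\nabla du^a,\nabla du^b\rangle$. We have $I\ge2X^*X-(X^*X)^2=X^*(I-k)X$. So \eqref{bochner} gives
\[
R+n\ge\tr\big((I-k)X(\ric+g)X^*\big)=\tr\big((I-k)(\tfrac12\Delta k-H+I+k)\big).
\]
With $h=\frac12\tr k-\frac14|k|^2$, it follows that
\[
R\ge\Delta h-C|\nabla du|^2-|k|^2,\qquad|\nabla h|\le C|\nabla du| .
\]
Let $f>0$ be the first eigenfunction of $-4\Delta+R$, with $\|f\|_2=1$. Since $\Delta f\ge-nf/4$, \eqref{sub} gives $f\le C$. Hence
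\[
\lambda\ge\fint\Big(4|\nabla f|^2-2f|\nabla f||\nabla h|-Cf^2\big(|\nabla du|^2+|k|^2\big)\Big)\ge-C\fint|\nabla du|^2,
\]
where we used the Poincar\'e inequality for $k$. Finally, $\lambda\ge-\fint R^-f^2\ge-C\fint R^-$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scalar}]
Give the Albanese torus the flat metric for which the Albanese map $\Phi$ is normalized. This map is an isomorphism on fundamental groups, and $\|\nabla d\Phi\|_2\le C\sqrt\delta$ by Theorem \ref{lambda}. The estimate now follows from Theorem \ref{main}(1) with $p=2$.

For optimality, the warped product formula shows that the metrics \eqref{string} have $R=-\frac{n-1}{n-2}|d\phi|_g^2$. Thus $|\lambda(M)|+\fint R^-\le C\|\partial\phi\|_2^2$, and the proof of Theorem \ref{sharp}(1) with $p=2$ applies.
\end{proof}

\begin{thebibliography}{HKMPR}
\small
\bibitem[AH]{AH} L. Ambrosio and S. Honda, \emph{Continuity of nonlinear eigenvalues in $\mathrm{CD}(K,\infty)$ spaces} is not used here; we use \emph{Local spectral convergence in $\mathrm{RCD}^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
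\bibitem[BQ]{BQ} D. Bakry and Z. Qian, \emph{Harnack inequalities on a manifold with positive or negative Ricci curvature}, Rev. Mat. Iberoam. 15 (1999).
\bibitem[BB]{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS, 2011.
\bibitem[BX]{BX} E. Bryden and Z. Xie, \emph{Torus and positive mass stability for metrics with Ricci curvature lower bound}, arXiv:2608.09067.
\bibitem[CMT]{CMT} G. Carron, I. Mondello and D. Tewodrose, \emph{Torus stability under Kato bounds on the Ricci curvature}, arXiv:2207.05419.
\bibitem[CC96]{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem[CC97]{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I}, J. Differential Geom. 46 (1997).
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
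\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem[Co]{Co} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).
\bibitem[Da]{Da} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour}, J. London Math. Soc. 55 (1997).
\bibitem[DN]{DN} G. De Philippis and J. N\'u\~nez-Zimbr\'on, \emph{The behavior of harmonic functions at singular points of RCD spaces}, arXiv:1909.05220.
\bibitem[FIKLN]{FIKLN} C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas and H. Narayanan, \emph{Reconstruction and interpolation of manifolds I: The geometric Whitney problem}, arXiv:1508.00674.
\bibitem[GLPS]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).
\bibitem[HKMPR]{HKMPR} S. Honda, C. Ketterer, I. Mondello, R. Perales and C. Rigoni, \emph{Gromov--Hausdorff stability of tori under Ricci and integral scalar curvature bounds}, arXiv:2311.01342.
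\bibitem[HP]{HP} S. Honda and Y. Peng, \emph{A note on the topological stability theorem from RCD spaces to Riemannian manifolds}, Manuscripta Math. 172 (2023).
\bibitem[KX]{KX} D. Kazaras and K. Xu, \emph{Drawstrings and flexibility in the Geroch conjecture}, preprint, 2023.
\bibitem[LNN]{LNN} M.-C. Lee, A. Naber and R. Neumayer, \emph{$d_p$ convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, arXiv:2010.15663.
\bibitem[LX]{LX} J. Li and X. Xu, \emph{Differential Harnack inequalities on Riemannian manifolds I: Linear heat equation}, Adv. Math. 226 (2011).
\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem[Lu]{Lu} G. Lusztig, \emph{Novikov's higher signature and families of elliptic operators}, J. Differential Geom. 7 (1972).
\bibitem[Ni]{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, and \emph{Addenda}, J. Geom. Anal. 14 (2004).
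\bibitem[Xu]{Xu} G. Xu, \emph{Integral of scalar curvature under volume non-collapse}, arXiv:2612.20365.
\end{thebibliography}
\end{document}
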